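\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ff}{{\mathbb F}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\fg}{{\mathfrak g}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Expansion beyond the girth bound\\ for arithmetic Ramanujan graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known bounds for the expansion of explicit Ramanujan graphs use either eigenvalues or girth.
Eigenvalues give vertex expansion of half the degree, and girth gives nothing for sets of more
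than $\sqrt n$ of the $n$ vertices. We prove a bound of a third kind for arithmetic graphs over
function fields. It yields explicit $(q+1)$-regular bipartite Ramanujan graphs in which, for every
$\gamma<1$, sets of at most $n^\gamma$ left vertices expand by a factor $q-O(q^\gamma)$.
For Morgenstern's graphs it shows that subgraphs on $n^\gamma$ vertices have average degree
$O(q^\gamma)$. This exponent is attained by subgraphs that come from subfields.
\end{abstract}

\section{Introduction}

We bound the size of a badly expanding set in an arithmetic graph from below, by showing that its
preimage in the covering tree spans a representation of a loop group.

Let $X$ be a connected $(q+1)$-regular graph on $n$ vertices. The graph is Ramanujan if every
eigenvalue other than $\pm(q+1)$ has absolute value at most $2\sqrt q$. For a set $S$ of vertices,
let $N(S)$ be its set of neighbors, and let $\deg_S(y)$ be the number of neighbors in $S$ of a
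vertex $y$. Expansion is called lossless if $|N(S)|\geq(1-\epsilon)(q+1)|S|$, with $\epsilon\to0$ as
$q\to\infty$. For $\rho\geq2$, define the excess
\[
E_\rho(S)=\sum_y\max\{\deg_S(y)-\rho+1,\,0\},
\]
so that $|N(S)|=(q+1)|S|-E_2(S)$. We estimate the excess with the following standard observation.

\begin{proposition}\label{P:peel}
Suppose that every nonempty $S'\subseteq S$ contains a vertex that has at most $t$ neighbors $y$ with
$\deg_{S'}(y)\geq\rho$. Then $E_\rho(S)\leq t|S|$.
\end{proposition}
\begin{proof}
Removing such a vertex from $S'$ lowers $E_\rho(S')$ by at most $t$.
\end{proof}

It was widely expected that the arithmetic Ramanujan graphs of \cite{LPS}, \cite{Mor} and their
variants expand losslessly. Kamber and Kaufman \cite{KK} showed that some of them do not, already for
sets of size $O(\sqrt n)$, and conjectured that those without suitable closed orbits of subgroups do.
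To our knowledge, no explicit family of Ramanujan graphs of fixed degree was known to expand by
essentially more than half the degree on all sets of size $\sqrt n$, even from one side of a
bipartition. We obtain lossless expansion for every exponent below one.

\begin{theorem}\label{T:U}
Let $q$ be a power of a prime $p\geq5$. The graphs $X_I$ of Section \ref{S:U} form an explicit infinite
family of $(q+1)$-regular bipartite Ramanujan graphs. For $0<\gamma<1$, and for $n$ large in terms of
$q$ and $\gamma$, every set $S$ of at most $n^\gamma$ left vertices has
\[
|N(S)|\geq(q-2-32q^\gamma)\,|S|.
\]
\end{theorem}

The same argument applies to the graphs of Morgenstern.

\begin{theorem}\label{T:M}
Let $q$ be an odd prime power and let $0<\gamma<1$. In a $(q+1)$-regular Morgenstern graph with $n$
large in terms of $q$ and $\gamma$, every set $S$ of at most $n^\gamma$ vertices spans at most
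$(12q^\gamma+3)|S|$ edges and has $E_3(S)\leq(12q^\gamma+3)|S|$.
\end{theorem}

The exponent of $q$ in Theorem \ref{T:M} cannot be lowered in general (Section \ref{S:M}), and by
\cite{KK} one cannot replace $E_3$ with $E_2$. Theorem \ref{T:U} concerns one side of the graph and stops
short of sets of linear size. We do not settle the two-sided or the linear-size question.

\section{Spectral bounds and girth bounds}\label{S:old}

For comparison we state the earlier bounds for a set $S$ of size $n^\gamma$, with $q$ and $\gamma<1$
fixed and $n\to\infty$. The spectral bounds are due to Kahale \cite{Kah}. In a Ramanujan graph, $S$
induces average degree at most $1+\sqrt q+o(1)$, and
\[
|N(S)|\geq\bigl((q+1)/2-o(1)\bigr)|S|.
\]
Both bounds are attained in arithmetic graphs \cite{KK}.

The girth bounds follow from the Moore bound for irregular graphs \cite{AHL}. If the girth is at least
$c\log_qn$, then $S$ induces average degree at most $1+q^{2\gamma/c}+o(1)$. If moreover $S$ lies on one
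side of a bipartite graph, then $E_2(S)=O(q^{4\gamma/c})|S|$. Thus girth gives lossless expansion for
$\gamma<c/4$ \cite{Kah}, \cite{MM}. The bipartite graphs of \cite{LPS} and \cite{Mor} have $c=4/3$.
Recent constructions reach $c=3/2$, using ramified unitary groups over number fields \cite{G32}, and
$c=8/5$ \cite{G85}. Since always $c\leq2$, no bound of this type can pass $\gamma=1/2$.

Explicit graphs with lossless expansion for sets of linear size are known, both one-sided \cite{CRVW}
and two-sided \cite{HLMRZ}. They are products with a small random-like graph and do not come with the
Ramanujan property. See \cite{HLW} for background.

Our proof uses the polynomial method, which was applied to lossless expanders of growing degree in
\cite{GUV} and \cite{KT}. Two local ideas come from incidence geometry. Three independent lines through a
point span a three-dimensional tangent space, as in the joints problem \cite{GK}, and two lines in a
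contact plane span that plane, as in \cite{ESZ}. To keep the degree of the graph fixed we replace
polynomials of bounded degree with forms in Pl\"ucker coordinates. These are generalized theta functions
in the sense of \cite{BL}, but we construct them directly.

\section{Trees of lattices}\label{S:tree}

We treat two groups together, indexed by $\nu\in\{1,2\}$. Let $k$ be an algebraically closed field of
characteristic $p>2\nu$, let $K=k((1/w))$, and let $V=K^{\nu+1}$, with basis $e_0,\ldots,e_\nu$.
For $\nu=1$, let $G=\SL_2(K)$. For $\nu=2$, let $G$ be the special unitary group of the form
$x_0\bar y_2+x_1\bar y_1+x_2\bar y_0$, where the bar fixes $k$ and $\bar w=-w$. Put
\[
\kappa=\nu(\nu+2),\qquad \rho=4-\nu,
\]
so that $(\kappa,\rho)$ is $(3,3)$ or $(8,2)$.

A lattice is a free $k[[1/w]]$-submodule of $V$ of full rank. Let
\[
L_0=k[[1/w]]^{\nu+1},\qquad L_1=L_0+k\,we_0.
\]
Call the $G$-translates of $L_0$ \emph{lines} and the $G$-translates of $L_1$ \emph{points}. A line and a
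point are adjacent if the first lattice is contained in the second. The resulting graph $\cT$ is the
Bruhat--Tits tree of $G$ \cite{Tits}.

We use two copies $A$ and $B$ of $\SL_2(k)$, both acting $K$-linearly on $V$ through $G$. The group $A$
acts by constant matrices, as $\SL_2(k)$ or as $\mathrm{SO}_3(k)$, and $e_s$ has weight $\nu-2s$. The group $B$
acts in the standard way on the pair $(we_0,e_\nu)$, and fixes $e_1$ if $\nu=2$. Then $A$ fixes $L_0$ and
$B$ fixes $L_1$, and each acts on the neighbors of its fixed vertex as on ${\mathbb P}^1(k)$. As $\cT$ is
connected, the group generated by $A$ and $B$ is transitive on edges.

Give the monomial $w^me_s$ the bidegree $(\nu m+s,\,m)$. By \emph{degree} we mean the first coordinate.
The group $A$ preserves the second coordinate and $B$ preserves the first. Let $U_A^+,U_A^-\subset A$ and
$U_B^+,U_B^-\subset B$ be the root subgroups that raise and lower the remaining coordinate, and let
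$s_A,s_B$ be the Weyl elements. With $E_{ab}$ the matrix units, $U_A^+$ is lower triangular and
$U_B^-=\{1+xw^{-1}E_{\nu0}\}$. Hence $U_A^+$ commutes with $U_B^-$. Likewise $U_A^-$ commutes with $U_B^+$.

Let $V_{\leq c}$ be the lattice spanned by the monomials of degree at most $c$, so that
$L_1=V_{\leq\nu}$. Each $V_{\leq c}$ is a scalar multiple of $L_1$ or, for $\nu=2$, of its dual lattice. So the
stabilizer of $L_1$ preserves every $V_{\leq c}$. For $r\geq1$, let $N_r$ be the group of $g\in G$ with
entries in $k[w,w^{-1}]$ such that $g-1$ raises degrees by at least $r$. The group $N_1$ contains
$U_A^+$ and is normalized by $B$.

We recall the wedge representation \cite{KP}, \cite{BL}. Let
\[
\cF=\varinjlim_{c\to-\infty}\ \bigwedge\nolimits^{\dim L_1/V_{\leq c}}(V/V_{\leq c}),
\]
where the map from $c$ to $c-1$ is exterior multiplication by the monomials of degree $c$. Every point
$y$ has a Pl\"ucker vector $[y]\in\cF$, defined up to a scalar. Any decreasing cofinal sequence of lattices
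gives the same limit, up to a scalar. Thus $G$ acts projectively on $\cF$, and $g[y]$ is proportional to
$[gy]$. We use the same letter for an element of $G$ and for a linear lift.

The groups $A$, $B$ and $N_1$ have natural lifts. For $A$ we use the exterior powers of $V/w^{-m}L_0$.
For $B$ and $N_1$ we identify $V/V_{\leq c}$ with the span of the monomials of degree greater than $c$.
The lifts of $A$ and $B$ are rational representations. A morphism from an affine space to $k^\ast$ is
constant, so the two lifts of $U_A^+$ agree, and the two commutation relations above hold on $\cF$.

The wedges of monomials form a basis of $\cF$. We grade $\cF$ by their total bidegree, normalized so that
$[L_1]$ has bidegree $(0,0)$. Fix $D\geq1$, and extend the grading to $\cF^{\otimes D}$. Each degree has
finite dimension, there are no negative degrees, and degree zero is spanned by $v=[L_1]^{\otimes D}$.
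The stabilizer of $L_1$ does not raise degrees, and for $g\in N_r$ the operator $g-1$ raises degrees by at
least $r$. In bidegree $(i,j)$ the weight for $B$ is $2j-2i/\nu$, and the weight for $A$ is
\[
\omega(i,j)=\nu D+2\nu j-2i.
\]
A Weyl element changes the sign of its own weight. Therefore
\begin{align}
s_A&:(i,j)\longmapsto(i+\omega(i,j),\,j), \label{E:sA}\\
s_B&:(i,j)\longmapsto(i,j^\ast),\quad\text{with }\ \omega(i,j)+\omega(i,j^\ast)=2\nu D. \label{E:sB}
\end{align}
We write the elements of $U_A^+$ as $u(x)=\sum_{a\geq0}x^au_a$, for $x\in k$, where the operator $u_a$ on
$\cF^{\otimes D}$ has bidegree $(a,0)$. Finally, let
\[
M=\text{the span of the vectors }[y]^{\otimes D},\text{ for all points }y\text{ of }\cT.
\]
The space $M$ is stable under $G$.

\section{A lower bound for subtrees}

Let $I\in k[w^\nu]$ have degree $\nu d$ in $w$, with $d\geq3$. Let $\Gamma_I$ be the group of $g\in G$ with
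entries in $k[w]$ and $g\equiv1\pmod I$.

\begin{theorem}[Main theorem]\label{T:main}
Let $h\geq1$ be an integer. Let $\Sigma$ be a nonempty subgraph of $\cT$ in which every line has at least
$4\kappa h+4$ neighbors and every point has at least $\rho$ neighbors. Then the points of $\Sigma$ meet at
least $(h+1)^{\kappa(d-3)}$ orbits of $\Gamma_I$.
\end{theorem}

\begin{lemma}\label{L:gen}
The space $M$ is bigraded. If $b_1L_0,\ldots,b_\rho L_0$ are distinct, with $b_l\in B$, then $M$ is spanned
by the images of $v$ under products of the operators $b_lu_ab_l^{-1}$.
\end{lemma}
\begin{proof}
Let $\fg_r$ be the part of degree $r$ of the Lie algebra of $G$. We first show that $\fg_1$ is spanned by
the tangent lines of the groups $b_lU_A^+b_l^{-1}$, and that $[\fg_1,\fg_r]=\fg_{r+1}$ for $r\geq1$.

For $\nu=1$, we have $\fg_r=w^r\,\mathrm{Lie}(B)$. Since $p$ is odd, $\mathfrak{sl}_2$ is perfect and is
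spanned by any three distinct nilpotent lines.

For $\nu=2$, we have $\fg_{r+4}=w^2\fg_r$, and the following are bases.
\begin{align*}
\fg_1:\quad&Y_1=E_{10}-E_{21},\quad Y_2=w(E_{01}+E_{12}),\\
\fg_2:\quad&Y_3=w\diag(1,-2,1),\\
\fg_3:\quad&Y_4=w(E_{10}+E_{21}),\quad Y_5=w^2(E_{01}-E_{12}),\\
\fg_4:\quad&Y_6=wE_{20},\quad Y_7=w^2(E_{00}-E_{22}),\quad Y_8=w^3E_{02}.
\end{align*}
The space $\fg_1$ is the standard representation of $B$, and $kY_1$ has the same stabilizer in $B$ as
$L_0$. So the two tangent lines span $\fg_1$. The second claim follows from $p\geq5$ and
\begin{gather*}
[Y_1,Y_2]=-Y_3,\quad[Y_1,Y_3]=3Y_4,\quad[Y_2,Y_3]=-3Y_5,\quad[Y_1,Y_4]=-2Y_6,\\
[Y_1,Y_5]=-Y_7,\quad[Y_2,Y_5]=-2Y_8,\quad[Y_1,Y_7]=w^2Y_1,\quad[Y_2,Y_7]=-w^2Y_2.
\end{gather*}

Let $H\subseteq N_1$ be generated by the groups $b_lU_A^+b_l^{-1}$. The term of degree $r$ of $g-1$ defines
a homomorphism $N_r\to\fg_r$ with kernel $N_{r+1}$, and commutators correspond to brackets. By induction
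$H\cap N_r$ maps onto $\fg_r$. So $N_1=HN_r$ for every $r$.

Let $M'$ be the span of $Hv$. This is the span in the statement, and it is graded by degree. For
$g\in N_1$ and $m\in M'$, the vector $gm$ agrees up to any given degree with an element of $Hm$. So every
homogeneous component of $gm$ lies in $M'$. It follows that $M'$ is the span of $N_1v$. In particular $M'$
is stable under $U_A^+$ and under $B$.

Put $R_0=kv$, and let $R_{l+1}$ be the span of $U_A^+R_l$ for $l$ even, and of $U_B^+R_l$ for $l$ odd.
These spaces are bigraded, increasing, and contained in $M'$. Suppose that $R_l$ is stable under $U_A^-$
and $U_B^-$, as is true for $l=0$. If $l$ is even, then $R_{l+1}$ is the span of $AR_l$, since the big cell
is dense in $A$. It is also stable under $U_B^-$, which commutes with $U_A^+$. For $l$ odd, exchange $A$
and $B$. Thus the union of the $R_l$ is stable under $A$ and $B$, and
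$M\subseteq\bigcup_lR_l\subseteq M'\subseteq M$.
\end{proof}

We write $M_{i,j}$ for the part of $M$ of bidegree $(i,j)$, and $M_i$, $M_{\leq i}$, $M_{<i}$ for the parts
of the indicated degrees.

\begin{lemma}\label{L:span}
Let $\Sigma$ be a nonempty subgraph of $\cT$ in which every line has at least $2\nu D+4$ neighbors and every
point has at least $\rho$ neighbors. Then the vectors $[y]^{\otimes D}$, for $y$ a point of $\Sigma$, span $M$.
\end{lemma}
\begin{proof}
Suppose that a linear form $\varphi\neq0$ on $M$ vanishes on all these vectors. Define the order of a point
$gL_1$ as the least $i$ with $\varphi(gM_{\leq i})\neq0$. This does not depend on the choice of $g$. Define the
order of a line as the least order of an adjacent point of $\cT$. Let $i$ be the least order of a line of
$\Sigma$. Then
\begin{equation}\label{E:min}
\varphi(gA\,M_{<i})=0\qquad\text{whenever }gL_0\in\Sigma.
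\end{equation}

Choose a line $gL_0\in\Sigma$ of order $i$, and $t=2\nu D+4$ of its neighbors in $\Sigma$. Since $k$ is
infinite, we may choose $g$ so that these neighbors are $g_lL_1$, where $g_l=gu(x_l)$ and
$x_1,\ldots,x_t\in k$ are distinct. The big cell is dense in $A$, so $\varphi gu(x)$ does not vanish on $M_i$
for all $x$. Let $j$ be least such that
\[
f(x)=\varphi gu(x)\big|_{M_{i,j}}
\]
is not identically zero. This is a polynomial in $x$ with values in the dual of $M_{i,j}$. Put
$\omega=\omega(i,j)$, and let $o_l$ be the order of vanishing of $f$ at $x_l$. We prove three inequalities.

First, $\deg f\leq\omega$. By \eqref{E:sA},
\[
u_aM_{i,j}\subseteq M_{i+a,j}=s_AM_{i+\omega-a,j}.
\]
For $a>\omega$ the form $\varphi g$ vanishes on this space, by \eqref{E:min}.

Second, $o_l\geq1$. For $i=0$ this holds because $\varphi(g_lv)=0$. Let $i>0$, and let
$g_lb_1L_0,\ldots,g_lb_\rho L_0$ be distinct lines of $\Sigma$ adjacent to $g_lL_1$. By Lemma \ref{L:gen},
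$M_i$ is spanned by the spaces $b_mu_aM_{i-a}$ with $a\geq1$. The form $\varphi g_l$ vanishes on each of
them, by \eqref{E:min}. So $f(x_l)=0$.

Third, $\omega\leq2\nu D+3o_l$. Choose a line of $\Sigma$ adjacent to $g_lL_1$ and different from $gL_0$.
It has the form $g_lbs_BL_0$ with $b\in U_B^-$. The element $b$ commutes with $u(x)$, and $b-1$ maps
$M_{i,j}$ into $\sum_{j'<j}M_{i,j'}$. By the choice of $j$,
\[
\varphi g_lb\,u(x)\big|_{M_{i,j}}=f(x_l+x).
\]
The coefficient of $x^{o_l}$ shows that $\varphi g_lb$ is nonzero on $M_{i+o_l,j}$. This space has weight
$\omega-2o_l$ for $A$. By \eqref{E:sB} and \eqref{E:sA}, for a suitable $j^\ast$,
\[
M_{i+o_l,j}=s_BM_{i+o_l,j^\ast}=s_Bs_AM_{i',j^\ast},\qquad i'=i+o_l+(2\nu D-\omega+2o_l).
\]
Now \eqref{E:min}, applied to the line $g_lbs_BL_0$, gives $i'\geq i$, as required.

Let $o\geq1$ be the smallest $o_l$. Then $to\leq\deg f\leq2\nu D+3o$. So $t\leq2\nu D+3$, a contradiction.
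\end{proof}

\begin{lemma}\label{L:forms}
Let $D=(2\nu+4)h$. There is a space $\Phi$ of linear forms on $M$, of dimension at least
$(h+1)^{\kappa(d-3)}$, such that for each $\varphi\in\Phi$ the set of points $y$ with
$\varphi([y]^{\otimes D})=0$ is stable under $\Gamma_I$.
\end{lemma}
\begin{proof}
The space is constructed in the next section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $D=(2\nu+4)h$, so that $2\nu D=4\kappa h$. Vanishing on an orbit of $\Gamma_I$ is one linear condition
on $\varphi\in\Phi$. By Lemma \ref{L:span}, only $\varphi=0$ vanishes on all points of $\Sigma$. So these
points meet at least $\dim\Phi$ orbits.
\end{proof}

\section{Construction of the forms}

We prove Lemma \ref{L:forms}. Put
\[
e=\lfloor(\nu d-3)/2\rfloor,\qquad\Lambda=w^{-e}k[w]^{\nu+1},\qquad W=\Lambda/I\Lambda.
\]
Call a point $y$ transversal if $y+\Lambda=V$ and $y\cap I\Lambda=0$. In that case let $W_y$ be the image of
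$y\cap\Lambda$ in $W$. The point $L_1$ is transversal. Let $r=\dim W_{L_1}$.

For $c$ sufficiently negative, $V_{\leq c}\cap\Lambda=0$, and $W$ is a subspace of the finite-dimensional
space $V/(V_{\leq c}+I\Lambda)$, with quotient $V/(V_{\leq c}+\Lambda)$. Project from $V/V_{\leq c}$ to
$V/(V_{\leq c}+I\Lambda)$, and contract with a volume form on this quotient. The volume forms can be chosen
compatibly as $c$ decreases, and we obtain a linear map
\[
\pi:\cF\longrightarrow\bigwedge\nolimits^rW.
\]
The vector $\pi[y]$ is a Pl\"ucker vector of $W_y$ if $y$ is transversal, and is zero otherwise. The group
$\Gamma_I$ preserves $\Lambda$ and acts trivially on $W$. So $\pi[gy]$ is a nonzero multiple of $\pi[y]$ for
$g\in\Gamma_I$.

Let $\Phi$ consist of the restrictions to $M$ of the linear forms that factor through $\pi^{\otimes D}$.
Their zero sets are stable under $\Gamma_I$. To bound $\dim\Phi$ we restrict the forms to a family of
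points through $L_1$ and count leading monomials.

For each parity of $c$, choose a basis of the constant matrices $\eta$ for which $w^{c+1}\eta$ lies in the
Lie algebra of $G$. We take
\[
\begin{array}{ll}
E_{10},\ \ E_{00}-E_{11},\ \ E_{01}&(\nu=1),\\
E_{10}-E_{21},\ \ E_{00}-E_{22},\ \ E_{01}-E_{12}&(\nu=2,\ c\text{ odd}),\\
E_{20},\ \ E_{10}+E_{21},\ \ \diag(1,-2,1),\ \ E_{01}+E_{12},\ \ E_{02}&(\nu=2,\ c\text{ even}).
\end{array}
\]
The matrices in one basis have disjoint supports. Introduce variables $\theta_{c,\eta}$, for
$0\leq c\leq2e$. There are $3(2e+1)$ of them if $\nu=1$ and $8e+5$ if $\nu=2$, hence at least $\kappa(d-3)$.
They fall into $2\nu+4$ classes, according to $\eta$ and the parity of $c$. Since $I\in k[w^\nu]$, the matrix
\[
\xi(\theta)=\sum_{c,\eta}\theta_{c,\eta}\,Iw^{-c-1}\eta
\]
lies in the Lie algebra of $G$. Each of the three spaces above is spanned by nilpotent matrices $\eta'$,
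and these have cube zero. A suitable product of exponentials of multiples of the $w^m\eta'$ is therefore a
family $g(\theta)\in G$, polynomial in $\theta$, $w$ and $w^{-1}$, with $g(\theta)=1+\xi(\theta)+O(\theta^2)$.
The lattices $y(\theta)=g(\theta)L_1$ lie between two fixed lattices, and are transversal for $\theta$ in a
Zariski neighborhood of zero.

For $0\leq a,b\leq e$ and $0\leq s\leq\nu$, put
\[
z_{a,s}=w^{a-e}e_s,\qquad
\lambda_{b,s}(x)=\text{the coefficient of }w^{-1}\text{ in }w^{b+e}x_s/I\quad(x\in V).
\]
The $z_{a,s}$ lie in $L_1\cap\Lambda$. The $\lambda_{b,s}$ vanish on $I\Lambda$, and they vanish on $L_1$
because $2e+1-\nu d\leq-2$. Extend the $z_{a,s}$ to a basis of $W_{L_1}$, and choose linear forms
$\mu_1,\ldots,\mu_r$ on $W$ that restrict to the dual basis. For $\theta$ near zero, $y(\theta)\cap\Lambda$ has a
basis dual to the $\mu_l$, which depends regularly on $\theta$. Let $z_{a,s}(\theta)$ be the member that
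specializes to $z_{a,s}$, and consider the matrix
\[
Z(\theta)=\bigl(\lambda_{b,s}(z_{a,s'}(\theta))\bigr)_{(b,s),(a,s')}.
\]
In $\mu_1\wedge\cdots\wedge\mu_r$, replace the factors that belong to a set of columns by the $\lambda_{b,s}$
that belong to a set of rows. The value of this form on $\pi[y(\theta)]$, divided by the value of
$\mu_1\wedge\cdots\wedge\mu_r$, is the corresponding minor of $Z(\theta)$, up to sign. This includes the empty
minor $1$. Hence $\dim\Phi$ is at least the dimension of the span, in $k[[\theta]]$, of the products of $D$
minors of $Z(\theta)$.

Since $g(\theta)^{-1}z_{a,s'}(\theta)\in L_1$ and $\lambda_{b,s}$ vanishes on $L_1$,
\[
\lambda_{b,s}(z_{a,s'}(\theta))=\lambda_{b,s}(\xi(\theta)z_{a,s'})+O(\theta^2)
=\sum_\eta\eta_{ss'}\,\theta_{a+b,\eta}+O(\theta^2).
\]
Fix a monomial order that refines the weight $\theta_{c,\eta}\mapsto c^2$. By the leading monomial of a
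power series we mean the largest monomial in its homogeneous part of lowest degree. Leading monomials are
multiplicative, and series with distinct leading monomials are linearly independent.

Consider the class of variables with matrix $\eta$ and parity $\epsilon\in\{0,1\}$, and choose $(s,s')$ with
$\eta_{ss'}\neq0$. A subset of the class has the form $\{\theta_{2b+\epsilon,\eta}:b\in J\}$, with
$J\subseteq\{0,\ldots,e-\epsilon\}$. Take the minor with rows $(b,s)$ and columns $(b+\epsilon,s')$, for $b\in J$.
Among the permutations $\sigma$ of $J$, only the identity maximizes $\sum_b(b+\sigma(b)+\epsilon)^2$. So the
minor has leading monomial $\prod_{b\in J}\theta_{2b+\epsilon,\eta}$.

Now multiply $h$ such minors for each of the $2\nu+4$ classes. Every monomial with all exponents at most
$h$ occurs as the leading monomial of such a product. Therefore $\dim\Phi\geq(h+1)^{\kappa(d-3)}$. \qed

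\section{Bounds for Morgenstern graphs}\label{S:M}

Let $q$ be odd, $k=\overline{\ff}_q$, $\nu=1$ and $x=1/w$. The generators of Morgenstern \cite{Mor} are the
$q+1$ matrices
\[
g_\alpha=\begin{pmatrix}1&\alpha\\ \alpha^q(x-1)&1\end{pmatrix},\qquad
\alpha\in\ff_{q^2},\quad\alpha^{q+1}=-1.
\]
They have determinant $x$, and $g_\alpha g_{-\alpha}=x$. Let $P\in\ff_q[x]$ be irreducible of even degree
$d\geq4$. The Morgenstern graph $X$ is the Cayley graph of the subgroup of $\PGL_2(q^d)$ generated by the
values of the $g_\alpha$ at a root of $P$. This subgroup has index at most two, so that
$q^{3d}/3\leq n\leq q^{3d}$.

View the vertices of $\cT$ as homothety classes of lattices. The $g_\alpha L_0$ are distinct neighbors of
$L_0$. So the reduced words in the $g_\alpha$ embed the universal cover of $X$ in $\cT$, with even words as
lines and odd words as points. Each $g_\alpha g_\beta/x$ lies in $\SL_2(k[w])$. If a word of length $2r$ is
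scalar at one root of $P$, then by Galois conjugation it is congruent to $x^r$ or to $-x^r$ modulo $P$.
Hence two points over the same vertex of $X$ lie in one orbit of $\Gamma_I$, for $I=w^dP(1/w)$.

\begin{proof}[Proof of Theorem \ref{T:M}]
Let $h=\lfloor q^\gamma\rfloor$. Since $h+1>q^\gamma$, for large $d$ we have
\[
(h+1)^{3(d-3)}>(q+1)n^\gamma.
\]
Let $S'\subseteq S$ be nonempty, and let $T=\{y:\deg_{S'}(y)\geq3\}$. Suppose that every vertex of $S'$ has at
least $12h+4$ neighbors in $T$. After a translation, $S'$ contains the identity. The lines over $S'$ and the
points over $T$ then span a subgraph $\Sigma$ to which Theorem \ref{T:main} applies. This gives
$|T|>(q+1)n^\gamma\geq(q+1)|S'|$, which is impossible.

So some vertex of $S'$ has at most $12h+3$ neighbors in $T$, and Proposition \ref{P:peel} gives the bound for
$E_3(S)$. It also follows that the subgraph induced on $S'$ has a vertex of degree at most $12h+3$, since
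otherwise $S'\subseteq T$. Removing such vertices one at a time gives the bound for the number of edges.
\end{proof}

To see that the exponent is right we use subfields, following \cite{KK}. Let $q=q_0^r$ with $r\geq3$ odd,
and let $P\in\ff_{q_0}[x]$ be irreducible of even degree prime to $r$. The generators for $q_0$ are among
those for $q$. So $X$ contains a regular subgraph of degree $q^{1/r}+1$ on at most $(3n)^{1/r}$ vertices.
As $\gamma$ decreases to $1/r$, this matches Theorem \ref{T:M} up to an absolute constant factor.

\section{Bounds for unitary graphs}\label{S:U}

Let $q$ be a power of $p\geq5$, $k=\overline{\ff}_q$ and $\nu=2$. We use the division algebra of Cartwright
and Steger \cite{CS}, with an involution. Unitary groups of division algebras over number fields were used
to construct Ramanujan bigraphs in \cite{BC}, \cite{BFG}.

Put $E=\ff_q(w)$, $F=\ff_q(w^2)$ and $z=(w+1)/(w-1)$, so that $\bar z=1/z$. After a constant change of basis,
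which does not affect $L_0$ or $\Gamma_I$, the hermitian form is $\sum_sx_s\bar y_s$. Let
\[
\tau=\begin{pmatrix}0&0&z\\1&0&0\\0&1&0\end{pmatrix},\qquad
\cD=\{g\in\mathrm{Mat}_3(k(w)):g^{(q)}=\tau g\tau^{-1}\},
\]
where $g^{(q)}$ is obtained by raising the coefficients in $k$ to the power $q$. The algebra $\cD$ is generated
by a diagonal copy of $\ff_{q^3}(w)$ and by $\tau$, with $\tau^3=z$. It is a cyclic division algebra over
$E$, ramified exactly at $w=\pm1$. As $\tau$ is unitary, $\cD$ is stable under conjugate transposition. Let
$\bG$ be the corresponding special unitary group over $F$, so that $\bG(F)=\cD\cap G$. It is anisotropic.

The place $v_1$ of $F$ given by $w^2=1$ splits in $E$, and $\bG(F_{v_1})$ is the group of elements of norm one
in a local division algebra. The order $\cD\cap\mathrm{Mat}_3(k[w])$ has completions $\ff_{q^3}[[\tau]]$ at
$w=-1$ and $\ff_{q^3}[[\tau^{-1}]]$ at $w=1$. These are maximal, so all of $\bG(F_{v_1})$ is integral.

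At infinity, $E/F$ ramifies and $\cD$ splits. The tree $\cT_q$ of $\bG(F_\infty)$ is $(q+1)$-regular. By
unramified descent it is the subtree of $\cT$ fixed by the semilinear map $x\mapsto\tau^{-1}x^{(q)}$ of $V$
\cite[Section 2]{Tits}. The group $\Gamma$ of elements of $\bG(F)$ with entries in $k[w]$ is discrete and
cocompact in $\bG(F_\infty)$ \cite{Har}. For $I$ monic and irreducible in $\ff_q[w^2]$, of degree $d\geq3$ in
$w^2$, define
\[
X_I=(\Gamma\cap\Gamma_I)\backslash\cT_q.
\]
The left vertices are the images of the lines. The groups $\Gamma\cap\Gamma_I$ are normal in $\Gamma$, and an
element $g\neq1$ lies in only finitely many of them. So, apart from finitely many $I$ that we discard, $X_I$
is a simple connected bipartite graph of degree $q+1$, and its girth tends to infinity with $d$. The quotient
$\Gamma/(\Gamma\cap\Gamma_I)$ embeds in $\SL_3(q^d)$ or $\SU_3(q^d)$. Thus $X_I$ has
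\begin{equation}\label{E:n}
n\leq c_q\,q^{8d}
\end{equation}
vertices, where $c_q$ is the number of vertices of $\Gamma\backslash\cT_q$. For fixed $q$, the graph is
obtained in time polynomial in $n$ by reducing a fixed finite list of matrices modulo $I$.

For the eigenvalues we use three known results. Fix a prime $\ell\neq p$, and identify
$\overline{\mathbb Q}_\ell$ with $\mathbb C$. The $L$-group of $\bG$ is $\PGL_3\rtimes\Gal(E/F)$, where
$\Gal(E/F)$ acts by the pinned involution.

\begin{enumerate}
\item[(a)] An irreducible automorphic representation $\Pi$ of $\bG$, necessarily cuspidal, has a continuous
semisimple parameter $\sigma:\Gal_F\to{}^L\bG$, unramified almost everywhere \cite{VLaf}. At every place
$v$, the semisimplification of $\sigma$ is a local parameter that depends only on $\Pi_v$. Local parameters are
compatible with normalized parabolic induction (\cite{GL}, Theorem 0.1 and its extension to non-split
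groups). For tori they are given by class field theory (\cite{LH} with \cite[Theorem I.9.6]{FS}).
\item[(b)] An irreducible $\ell$-adic representation of $\Gal_F$ that is unramified almost everywhere is pure
of some real weight \cite[Section VII]{LLaf}.
\item[(c)] For a representation that is pure of weight $\beta$, at every place the $i$-th graded part of the
monodromy filtration has weight $\beta+i$ \cite[1.8.4]{Del}.
\end{enumerate}

For related uses of purity with these parameters, see \cite{GHS}.

\begin{proposition}\label{P:Ram}
The graphs $X_I$ are Ramanujan.
\end{proposition}
\begin{proof}
Let $\lambda\neq0$ be an eigenvalue. Then $\lambda^2-q-1$ is an eigenvalue of the distance two operator on the
left vertices. Functions on these vertices extend to automorphic forms on $\bG$ that are invariant under
$\bG(F_{v_1})$. So there is an irreducible automorphic $\Pi$, with $\Pi_{v_1}$ trivial, such that this eigenvalue
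occurs on a vector of $\Pi_\infty$ fixed by the stabilizer of $L_0$. The representation $\Pi_\infty$ is a
subquotient of the principal series of an unramified character of the diagonal torus $E_\infty^\ast$. Let
$\zeta$ be the value of the character at a uniformizer. The vertices at distance two from a vertex lie on
three consecutive horocycles, in numbers $1$, $q-1$ and $q^2$. Hence
\begin{equation}\label{E:lam}
\lambda^2=q\,(2+\zeta+\zeta^{-1}).
\end{equation}
Let $\sigma$ be a parameter for $\Pi$. By (a), in its semisimplification at infinity the inertia group acts
through the pinned involution, and a Frobenius element of $E_\infty$ acts as $\diag(\zeta,1,\zeta^{-1})$. The
inertia invariants in $\mathfrak{sl}_3$ form the principal $\mathfrak{sl}_2$, on which the Frobenius
eigenvalues are $\zeta,1,\zeta^{-1}$.

By (b), the representation $\Ad\sigma$ on $\mathfrak{sl}_3$ is a direct sum of pure parts. This is a grading of
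the Lie algebra by real weights. It is therefore the eigenspace decomposition of $\mathrm{ad}\,\delta$, for a
semisimple $\delta\in\mathfrak{sl}_3$ that is fixed by $\Ad\sigma$. The image of $\Ad\sigma$ contains an outer
automorphism, so $\delta$ has eigenvalues $a,0,-a$ for some real $a\geq0$.

Suppose that $a=0$. If the monodromy operator at infinity is zero, then $|\zeta|=1$ by (c). Otherwise it is a
nonzero element of $\mathfrak{sl}_3$ that, in the Weil--Deligne representation, is fixed by inertia and has
Frobenius eigenvalue $q^{\pm1}$. Then $\zeta=q^{\pm1}$.

Suppose that $a>0$. Then $\delta$ is regular, and $\sigma(\Gal_E)$ lies in a torus. So the restriction of
$\Ad\sigma$ to $\Gal_E$ is a sum of characters, of weights $0,0,\pm a,\pm a,\pm2a$ at every place. We compare
it with a parameter $\sigma_0$ of the trivial automorphic representation. By the Satake parameters and the
Chebotarev theorem, the restriction of $\Ad\sigma_0$ to $\Gal_E$ is a sum of powers of the cyclotomic character,
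of weights $0,0,\pm2,\pm2,\pm4$. By (a), $\sigma$ and $\sigma_0$ have the same semisimplification at $v_1$. So
$a=2$, and $|\zeta|=q^{\pm1}$.

If $|\zeta|=1$, then $\lambda^2\leq4q$ by \eqref{E:lam}. If $|\zeta|=q^{\pm1}$, then \eqref{E:lam} is real and
positive only for $\zeta=q^{\pm1}$, and $\lambda=\pm(q+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:U}]
By Proposition \ref{P:Ram} only the expansion remains. Let $h=\lfloor q^\gamma\rfloor$. By \eqref{E:n}, for large
$d$ we have
\[
(h+1)^{8(d-3)}>(q+1)n^\gamma.
\]
Let $S'\subseteq S$ be nonempty, and let $T=\{y:\deg_{S'}(y)\geq2\}$. If every vertex of $S'$ had at least
$32h+4$ neighbors in $T$, then Theorem \ref{T:main} would apply to the preimage in $\cT_q$ of the subgraph induced
on $S'\cup T$. It would give $|T|>(q+1)|S'|$, which is impossible. So $E_2(S)\leq(32h+3)|S|$, by Proposition
\ref{P:peel}.
\end{proof}

\section{Comparison of the bounds}

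Table \ref{Table:cmp} lists the exponent of $q$ in each bound, for sets of size $n^\gamma$. Smaller is better,
and exponent $1$ means that the bound is of the order of the degree.

\begin{table}[ht]
\begin{center}
\begin{tabular}{lccccc}
\toprule
$\gamma$ &$1/5$ &$1/3$ &$2/5$ &$1/2$ &$9/10$\\
\midrule
Spectral bound &$1/2$ &$1/2$ &$1/2$ &$1/2$ &$1/2$\\
Girth bound, $c=4/3$ &$3/10$ &$1/2$ &$3/5$ &$3/4$ &$1$\\
Theorem \ref{T:M} &$1/5$ &$1/3$ &$2/5$ &$1/2$ &$9/10$\\
\midrule
Spectral bound &$1$ &$1$ &$1$ &$1$ &$1$\\
Girth bound, $c=8/5$ &$1/2$ &$5/6$ &$1$ &$1$ &$1$\\
Theorem \ref{T:U} &$1/5$ &$1/3$ &$2/5$ &$1/2$ &$9/10$\\
\bottomrule
\end{tabular}
\end{center}
\caption{Exponents for the average degree of a subgraph of a bipartite Morgenstern graph (top), and for the
loss $E_2(S)/|S|$ of a left set in a bipartite Ramanujan graph (bottom).}
\label{Table:cmp}
\end{table}

For subgraphs of Morgenstern graphs the new exponent improves on both earlier ones for all $0<\gamma<1/2$.
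Together with the spectral bound it gives average degree $O(q^{\min\{\gamma,1/2\}})$. For vertex expansion, the
lossless range grows from $\gamma<2/5$ to $\gamma<1$. The constant $4\kappa$ in Theorem \ref{T:main} costs a factor
that is exponential in $d$, and this is what separates Theorem \ref{T:U} from sets of linear size.

\end{document}
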